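# Soliton resolution for the spherically symmetric Einstein–Yang–Mills equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the SU(2) Einstein–Yang–Mills equations in spherical symmetry, with the standard magnetic ansatz. We prove that every asymptotically flat solution with complete future null infinity converges to a single static solution. The limit is Minkowski space, a Bartnik–McKinnon soliton, or a Schwarzschild, colored or Reissner–Nordström black hole. All remaining mass is radiated to null infinity. There is no smallness assumption, and the convergence holds in continuous time. If the data contain a trapped sphere, completeness is automatic.

## 1. Introduction

### Previous results

The soliton resolution conjecture says that a global solution of a nonlinear field equation splits into solitons and radiation. Kenig, Lawrie and Schlag [KLS] proved it for corotational wave maps outside a ball, using the channel of energy method of Duyckaerts, Kenig and Merle [DKM]. Their theorem was extended to all equivariance classes [KLLS], to wormholes [R], and recently by Jeong to the corotational Skyrme model [J]. Critical equivariant wave maps were treated in [DKMM, JL]. In all these problems the spacetime is fixed.

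For self-gravitating fields the corresponding statement is the final state conjecture. Christodoulou [C] showed that a spherical scalar field with nonzero final mass settles down to a Schwarzschild black hole. Dafermos and Rodnianski [DR1] proved decay rates, allowing an additional Maxwell field. In these models the scalar field has no nontrivial regular equilibria.

The basic gravitating model with solitons is the Einstein–Yang–Mills (EYM) system. It has infinitely many static solitons [BM] and colored black holes [B], constructed rigorously in [SW, SWY, BFM]. Numerically, they are the end states of solutions at the thresholds of collapse [CCB, CHM].

Rigorous results on EYM dynamics include small-data stability [F], extension principles [LW] and trapped surface formation [AMY]. On a fixed Schwarzschild background, decay is known for small energy [GH], and the large-data picture was studied numerically in [BRZ]. To my knowledge, no large-data convergence theorem was known for EYM, or for any other asymptotically flat Einstein–matter system with solitons.

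### The equations

In Bondi coordinates the metric and the connection are

$$-\sigma^2N\,du^2-2\sigma\,du\,dr+r^2d\omega^2,\qquad w\tau_1\,d\vartheta+(w\tau_2\sin\vartheta+\tau_3\cos\vartheta)\,d\varphi .$$

Put

$$N=1-\frac{2m}r,\quad h=\sigma N,\quad W=\tfrac14(1-w^2)^2,\quad f=W'=w^3-w,$$

$$D_+=\partial_r,\quad D_-=\partial_r-\frac2h\partial_u,\quad p=D_+w,\quad q=D_-w .$$

The integral curves of $D_+$ and $D_-$ are the outgoing and ingoing light rays. In the usual units the equations are

$$\sigma_r=\frac{2\sigma p^2}{r},\qquad D_\pm m=N(D_\pm w)^2+\frac{2W}{r^2},\qquad 2p_u=(hp)_r-\frac{\sigma f}{r^2}. \tag{1}$$

**Definition.** A *complete solution* is a solution of (1) on $\mathcal D=\{u\ge0,\ r\ge r_0(u),\ r>0\}$, with $w,p,m\in C^1$ and $\sigma$ continuous, such that:

* either $r_0\equiv0$, or $r_0>0$ is an ingoing ray, that is, $r_0'=-h/2$;
* $m\ge0$, $N>0$, and $\sigma\to1$ as $r\to\infty$;
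* the data are asymptotically flat: for some $\varepsilon_0\in(0,1)$,

$$M_0:=m(0,\infty)<\infty,\qquad w_r(0,r)=O(r^{-1-\varepsilon_0}). \tag{2}$$

The normalization of $\sigma$ makes $u$ the Bondi time, so $0\le u<\infty$ expresses completeness of future null infinity. No bound uniform in $u$ is assumed. In particular, $\inf N$ may be zero.

Let $\mathfrak S_M$ be the set of static solutions $S=(w_S,m_S,\sigma_S)$ with the following properties. Each is defined on the maximal interval $(r_S,\infty)$, $r_S\ge0$, on which it is regular with $N>0$. It has $m_S\ge0$ there. At infinity, $m_S\to M$, $\sigma_S\to1$, and $w_S$ and $rw_S'$ are bounded.

Section 6 shows that every such solution is one of the following:

1. Minkowski space, with $w\equiv\pm1$.
2. A Bartnik–McKinnon soliton: $r_S=0$ is a regular center, $w$ is nonconstant, and $w(\infty)=\pm1$.
3. A Schwarzschild or colored black hole: $r_S>0$ is a regular nondegenerate horizon, and $w(\infty)=\pm1$.
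4. A magnetic Reissner–Nordström black hole: $w\equiv0$ and $M\ge1$.

### Results

**Theorem 1.** For every complete solution, the Bondi mass $M(u)=m(u,\infty)$ and the radiation field $\nu(u)=-2\lim_{r\to\infty}w_u$ exist, and

$$M(u)=M_f+\tfrac12\int_u^\infty\nu^2$$

for some $M_f\ge0$. There is a single $S\in\mathfrak S_{M_f}$ such that, for every $a>r_S$, as $u\to\infty$,

$$\int_a^\infty\Big(|w_r-w_S'|^2+\frac{|w-w_S|^4}{r^2}\Big)dr+\sup_{r\ge a}\Big(|m-m_S|+|\sigma-\sigma_S|+\big|w_u+\tfrac12\nu\big|\Big)\longrightarrow0 .$$

Moreover, $r_S\ge\lim_{u\to\infty}r_0(u)$.

Each static solution is its own limit, so the list above cannot be shortened.

For the second theorem, write the metric as $-\Omega^2dU\,dV+r^2d\omega^2$.

**Theorem 2.** Take smooth characteristic data on $\{U=0,\ V\ge0\}\cup\{V=0,\ 0\le U\le U_1\}$ with $r>0$, $r_U<0$ and $m\ge0$. On the outgoing cone assume $r_V>0$, $r\to\infty$ and (2). Suppose that the sphere $(U_1,0)$ is trapped or marginally trapped, that is, $r_V(U_1,0)\le0$. Then the exterior region of the development is a complete solution. It converges, as in Theorem 1, to a Schwarzschild, colored or Reissner–Nordström black hole.

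Thus in this model the only alternative to convergence is an incomplete null infinity. We do not address whether that alternative is nongeneric, which is weak cosmic censorship. We also do not claim rates, or convergence on the horizon or at the center itself.

### Method

The arguments of [KLS, KLLS, J] treat the far region as a perturbation of a free wave. Here finite mass only gives $|w|\lesssim r^{1/3}$, and the flat Yang–Mills equation is scale invariant. The far region is therefore fully nonlinear. The proof replaces channels of energy by three steps.

* A Morawetz estimate with a moving cutoff shows that at late times the mass outside radius $r$ is $O(1/r)$ (Section 3).
* A rigidity theorem shows that all late-time limits are static (Section 5). It rests on a gap property: on an outward cone, $\sup r|w_u|$ is either zero or bounded below.
* There are only countably many static solutions of a given mass (Section 6). This gives convergence in continuous time without any spectral information.

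## 2. Preliminary estimates

Fix a complete solution. Constants may depend on it. Define

$$\Phi=2m-\frac{4W}r,\qquad \kappa=\frac{\Phi}{Nr^2},\qquad g=\frac{f}{Nr^2}.$$

From (1) we get

$$h_r=\kappa h,\qquad (D_-+\kappa)p=g,\qquad (D_++\kappa)q=g, \tag{3}$$

$$w_u=\tfrac12h(p-q),\qquad m_u=\tfrac12hN(p^2-q^2). \tag{4}$$

We have $0<\sigma,N,h\le1$. Every ingoing ray, followed to the past, reaches $u=0$, and $m$ does not decrease along the way. Hence $m\le M_0$.

Fix $R_0>4M_0+r_0(0)+1$ and put $E(u,r)=M(u)-m(u,r)$. For $r\ge R_0$,

$$\int_r^\infty\Big(p^2+\frac W{\rho^2}\Big)d\rho\le2E(u,r),\qquad \sigma,\ N,\ h=1+O(1/r).$$

At some point of $[r,2r]$ we have $W\le CrE(u,r)$. Also $|\partial_r(w^3/3-w)|\le r(p^2+W/r^2)$. Therefore

$$|w(u,r)|^3\le C\big(1+rE(u,r)\big). \tag{5}$$

In particular $w=O(r^{1/3})$ and $\kappa=O(r^{-5/3})$.

Along a ray of either family, $\int W\rho^{-2}d\rho\le M_0$. Since $|f|\le C(1+W^{3/4})$, Hölder's inequality gives

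$$\int_{\rho\ge r}|g|\,d\rho\le Cr^{-1/4}\quad\text{along any ray, for } r\ge R_0. \tag{6}$$

Now integrate (3) and use (2). We obtain, for a continuous function $\nu$,

$$|p|\le Cr^{-1/4},\qquad hq=\nu(u)-\int_r^\infty hg\,d\rho=\nu(u)+O(r^{-1/4}). \tag{7}$$

By (4), $w_u\to-\nu/2$ and $m_u\to-\nu^2/2$ as $r\to\infty$, locally uniformly in $u$. So $M'=-\nu^2/2$. This proves the mass formula in Theorem 1 and shows that $\nu\in L^2(0,\infty)$.

## 3. No mass remains at intermediate distances

**Proposition 3.** For all large $r$, $\ \limsup_{u\to\infty}E(u,r)\le C/r$.

*Proof.* Let $J=hp^2/2-\sigma W/r^2$. Multiplying the last equation of (1) by $p$ and by $w$ gives

$$(p^2)_u-J_r=\frac{\sigma mp^2}{r^2}-\frac{2\sigma W}{r^3}, \tag{8}$$

$$2(wp)_u-(hwp)_r=-hpq-\frac{\sigma wf}{r^2}. \tag{9}$$

*Step 1: an averaged bound.* We use an $r^p$-weighted estimate in the sense of [DR2]. For $\gamma=1+\varepsilon_0$ and $r\ge R_1$, with $R_1$ large, (8) gives

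$$(r^\gamma p^2)_u-(r^\gamma J)_r=-\Big(\frac{\gamma h}2-\frac{\sigma m}r\Big)r^{\gamma-1}p^2-(2-\gamma)\sigma r^{\gamma-3}W\le-c\,r^{\varepsilon_0}m_r .$$

Integrate over $0\le u\le\bar u$, between $r=R_1$ and a distant ingoing ray. The term on that ray is $-r^{\gamma-2}\sigma W\le0$. The term on $r=R_1$ is at most $C\bar u$. The initial term is bounded by (2). Letting the ray go to infinity, we get

$$\int_0^{\bar u}E(u,r)\,du\le C(1+\bar u)\,r^{-\varepsilon_0}\qquad(r\ge R_1). \tag{10}$$

*Step 2: a moving Morawetz estimate.* Put

$$\Pi=p^2-\tfrac12m_r,\qquad \Theta=J-\tfrac12m_u=\tfrac h4\big((2-N)p^2+Nq^2\big)-\frac{\sigma W}{r^2}.$$

Then $\Pi_u-\Theta_r$ equals the right side of (8), and $|\Pi|\le Cm_r$ for $r\ge R_0$.

Choose a smooth $\phi\ge0$ supported in $[1,2]$ with $\int\phi^4=1$, and let $\psi(s)=\int_0^s\phi^4$. For small $\delta$, large $R$, and $u_0>0$, set

$$L(u)=R+\delta|u-u_0|,\qquad \zeta=L^{-1}\phi^4(r/L),\qquad \chi=(1-r^{-1/2})\,\psi(r/L).$$

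By (8) and (9),

$$\partial_r\big(\chi\Theta+\tfrac38\zeta hwp\big)-\partial_u\big(\chi\Pi+\tfrac34\zeta wp\big)=Q_1+Q_2+Q_3,$$

where

$$\begin{aligned}
Q_1&=\tfrac12r^{-3/2}\psi\,\Theta+\chi\sigma\big(2Wr^{-3}-mp^2r^{-2}\big),\\
Q_2&=\zeta\big[(1-r^{-1/2})\Theta+\tfrac38(hpq+\sigma wfr^{-2})\big]-\chi_u\Pi,\\
Q_3&=-\tfrac38(2\zeta_u-h\zeta_r)\,wp .
\end{aligned}$$

For large $R$, the coefficients of $p^2$, $q^2$ and $W$ in $Q_1$ are nonnegative. So $Q_1\ge0$.

Let $e=p^2+q^2+(1+w^4)/r^2$. We have $|\chi_u|\le2\delta\zeta$ and

$$\tfrac14(p^2+q^2)+\tfrac38pq\ge\tfrac1{16}(p^2+q^2),\qquad \tfrac38wf-W\ge\tfrac18w^4-\tfrac14 .$$

Hence $Q_2\ge\big(\frac1{16}-C\delta-CR^{-1/2}\big)\zeta e-C\zeta r^{-2}$.

Since $|\nabla\zeta|\le CL^{-2}\phi^3(r/L)$, Young's inequality with exponents $2,4,4$ gives $|Q_3|\le\frac1{64}\zeta e+CL^{-3}\mathbf 1_{[L,2L]}(r)$.

Fix $\delta$ small. For all large $R$ we then have

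$$Q_1+Q_2+Q_3\ge\tfrac1{32}\zeta e-CL^{-3}\mathbf 1_{[L,2L]}(r).$$

Now fix $R$ and let $u_0\to\infty$. By (10) there are $u_1\in[u_0/4,u_0/2]$ and $u_2\in[2u_0,3u_0]$ with $E(u_i,L(u_i))\to0$. Integrate over $u_1\le u\le u_2$.

* The flux at infinity is $\frac14\int_{u_1}^{u_2}\nu^2=o(1)$.
* By (5) and Cauchy–Schwarz, the term at $u=u_i$ is $O\big(E(u_i,L(u_i))+L(u_i)^{-1/6}\big)=o(1)$.
* The error term contributes at most $C\int L^{-2}du\le C/R$.

Therefore

$$\int_{u_1}^{u_2}\!\!\int\zeta e\,dr\,du\le C/R+o(1).$$

*Step 3.* Let $\mathcal E(u)=\int\phi^4(s)E(u,sL(u))\,ds$. Since $M'\le0$ and $|m_u|+m_r\le Ce$, we have $\mathcal E'\le C\int\zeta e\,dr$. Hence

$$E(u_0,2R)\le\mathcal E(u_0)\le E(u_1,L(u_1))+C/R+o(1)=C/R+o(1).\qquad\square$$

## 4. Late-time limits

Let $u_j\to\infty$. Call $a>0$ *admissible* for this sequence if there is $c>0$ with the following property: for every $\ell$ and all large $j$,

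$$N\ge c\quad\text{on }\mathcal D\cap\{|u-u_j|\le\ell,\ r\ge a\}.$$

The radius $R_0$ is always admissible.

**Proposition 4.** Let $a$ be admissible. Then $a>\lim r_0$. Along a subsequence, the translates by $u_j$ of $w,m,h,p$ and $q-\nu/h$ converge locally uniformly on $\mathbb R\times[a,\infty)$. The limits $w,m,h,p,q$ form a smooth solution of (1). For this solution $N$ and $h$ are bounded below, and for all multi-indices $\alpha$,

$$0\le M_f-m\le C/r,\qquad |\partial^\alpha w|+|\partial^\alpha m|+r|\partial^\alpha(h-1)|\le C_\alpha r^{-|\alpha|}. \tag{11}$$

*Proof. Bounds.* On the sets in the definition of admissibility, $\int p^2dr\le M_0/c$. So $w$ is bounded for $r\le R_0$, and $h\ge c'>0$ by the equation for $\sigma$.

If $a\le\lim r_0$, then $r_0'\le-c'/2$ on $[u_j-1,u_j+1]$ for all large $j$. This contradicts the convergence of $r_0$. So $a>\lim r_0$.

Integrating (3) inward from $R_0$ now extends (7) to $r\ge a$. The constants do not depend on $\ell$, provided $j$ is large.

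*Convergence.* We have $\int_{u_j-\ell}^{u_j+\ell}\nu^2\to0$. By (1), (4) and (7), the translates of $w$ and $m$ are therefore locally equicontinuous. Pass to a locally uniformly convergent subsequence.

Then $h=\exp(-\int_r^\infty\kappa)$ converges locally uniformly, and it is uniformly Lipschitz in $r$. So the ingoing rays converge. Integrate (3) from a large radius, and use (6) and (7) to control the tails. It follows that $p$ and $q-\nu/h$ converge locally uniformly, and that their limits satisfy

$$p=-\int_r^\infty g\,e^{\int_r^\rho\kappa}\,d\rho\ \ \text{along }D_-,\qquad q=-\int_r^\infty g\,e^{\int_r^\rho\kappa}\,d\rho\ \ \text{along }D_+ . \tag{12}$$

The translates of $\nu$ tend to zero in $L^2_{\rm loc}$. So (4) and the equations for $w_r$ and $m_r$ pass to the limit, and the limits $w,m$ are $C^1$.

Proposition 3 gives $0\le M_f-m\le C/r$. By (5), the limit $w$ is bounded. Thus $\kappa,g=O(r^{-2})$, and (12) gives $p,q=O(1/r)$.

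*Smoothness.* Write $F\in S_k^b$ if $F\in C^k$ and $|\partial^\alpha F|\le Cr^{b-|\alpha|}$ for $|\alpha|\le k$. We know that $w,m\in S^0_1$.

Suppose $w,m\in S_k^0$. Then $\kappa,g\in S_k^{-2}$, and so $h-1,\ q\in S_k^{-1}$.

The ingoing ray $\rho\mapsto(\Gamma(\rho;u,r),\rho)$ through $(u,r)$ satisfies

$$\partial_\rho\Gamma=-2/h(\Gamma,\rho),\qquad \partial_r\Gamma=2h(u,r)^{-1}\partial_u\Gamma .$$

For $1\le i\le k$ we have $\partial_u^i(1/h)=O(\rho^{-1-i})$, which is integrable. The variational equations therefore give $|\partial^\alpha_{u,r}\Gamma|\le Cr^{1-|\alpha|}$ for $1\le|\alpha|\le k$, uniformly in $\rho\ge r$.

Differentiating (12) gives $p\in S_k^{-1}$. Then (1) and (4) give $w,m\in S^0_{k+1}$. Induction proves (11). $\square$

## 5. Rigidity

**Theorem 5.** A smooth solution of (1) on $\mathbb R\times[a,\infty)$ that satisfies (11), with $N$ and $h$ bounded below and $m\ge0$, is static.

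Fix such a solution for the rest of this section.

### 5.1. Blow-downs

Put $t=u+r$ and $\tilde w(t,r)=w(t-r,r)$. By (1) and (11),

$$\tilde w_{tt}-\tilde w_{rr}+f(\tilde w)/r^2=O(r^{-3}). \tag{13}$$

Let $\lambda_j\to\infty$ and $t_j\in\mathbb R$. A subsequence of $\tilde w(t_j+\lambda_jt,\lambda_jr)$ converges in $C^\infty_{\rm loc}(\{r>0\})$. The limit $v$, which we call a *blow-down*, satisfies

$$v_{tt}-v_{rr}+f(v)/r^2=0,\qquad |\partial^\alpha v|\le C_\alpha r^{-|\alpha|}.$$

**Lemma 6.** Let $v$ be a blow-down, and let $\varphi$ be either $v_t$ or $tv_t+rv_r$. If $\varphi$ vanishes on a half-line $\{t-r=\xi_0,\ r\ge r_1\}$, then $\varphi\equiv0$.

*Proof.* Put $\xi=t-r$ and $\eta=t+r$. By translation and scale invariance,

$$\varphi_{\xi\eta}=-\frac{f'(v)\,\varphi}{(\eta-\xi)^2}.$$

Fix a large $\eta_1$. For $\xi<\eta_1$ let $Y(\xi)=\sup_{\eta\ge\eta_1}|\varphi(\xi,\eta)|$. The bounds on $v$ show that $Y$ is locally bounded and that $\varphi_\xi\to0$ as $\eta\to\infty$.

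Integrating from $\eta=\infty$ gives $|\varphi_\xi|\le CY(\xi)/(\eta_1-\xi)$ for $\eta\ge\eta_1$. Since $Y(\xi_0)=0$, Gronwall's inequality gives $Y=0$ on $(-\infty,\eta_1)$.

So $\varphi$ vanishes on the whole ingoing line $\eta=\eta_1$. The time-reversed argument gives $\varphi=0$ on $\{\xi<\eta_1\}$. Finally, $\eta_1$ is arbitrarily large. $\square$

**Lemma 7.** If a blow-down $v$ is independent of $t$, then $|v|\le1$.

*Proof.* We have $r^2v''=f(v)$ on $(0,\infty)$. Suppose $v(r_1)>1$.

If $v'(r_1)\ge0$, then $v$ is increasing and strictly convex for $r>r_1$, hence unbounded. If $v'(r_1)<0$, then $v''\ge c/r^2$ on $(0,r_1)$, so $v$ is unbounded near $0$. Both cases are impossible. The same argument applies to $-v$. $\square$

**Lemma 8.** As $r\to\infty$, $rw_u\to0$ uniformly in $|t|\le2r$.

*Proof.* It suffices to show that every blow-down $v$ with $t_j=0$ is independent of $t$.

Let $y(\tau,s)=\tilde w(se^\tau,e^\tau)$. For $|s|\le1$, equation (13) becomes

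$$y_{\tau\tau}-2sy_{\tau s}-y_\tau-\big((1-s^2)y_s\big)_s-f(y)=O(e^{-\tau}).$$

Multiplying by $y_\tau$ gives a monotonicity formula of the type used in [AM]:

$$\frac d{d\tau}\int_{-1}^1\Big(\tfrac12y_\tau^2+\tfrac12(1-s^2)y_s^2-W(y)\Big)ds=y_\tau(\tau,1)^2+y_\tau(\tau,-1)^2+O(e^{-\tau}).$$

The integral is bounded by (11). Hence $\int^\infty y_\tau(\tau,1)^2d\tau<\infty$, and so $tv_t+rv_r=0$ on $t=r$. By Lemma 6, $v=F(t/r)$. Here $F$ is smooth and bounded on all of $\mathbb R$, and

$$\big((1-s^2)F'\big)'+f(F)=0. \tag{14}$$

Suppose $F(1)>1$. Then the identity $(s^2-1)F'=\int_1^sf(F)$ gives $F'\ge f(F(1))/(s+1)$ for $s>1$. This contradicts boundedness. By the symmetries of (14), $|F(\pm1)|\le1$.

The function $G=\frac12(1-s^2)F'^2+W(F)$ satisfies $G'=sF'^2$. So $G\le\frac14$ on $[-1,1]$, and hence $F^2\le2$ there.

We claim that $F\le1$ on $[-1,1]$. If $F=1$ at an endpoint, then $G=0$ on the adjacent half of the interval, and $F\equiv1$ on $[-1,1]$.

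Otherwise $F-1$ is negative at both endpoints. If it is positive somewhere, it has at least three nodal intervals. It solves

$$-\big((1-s^2)(F-1)'\big)'=F(F+1)\,(F-1),\qquad F(F+1)\le2+\sqrt2<6 .$$

Its restrictions to three nodal intervals span a three-dimensional space on which the Rayleigh quotient of the Legendre operator is less than $6$. This is impossible, because the first three eigenvalues are $0,2,6$. The claim follows.

Applying the claim to $-F$ gives $|F|\le1$ on $[-1,1]$. Then (14) yields

$$\int_{-1}^1(1-s^2)F'^2=\int_{-1}^1(F^4-F^2)\le0 .$$

So $F'=0$ on $[-1,1]$. Thus $v_t=0$ on $t=r$, and Lemma 6 gives $v_t\equiv0$. $\square$

### 5.2. Estimates on cones

Let

$$T=h^{-1}\partial_u=\tfrac12(D_+-D_-),\qquad z=Tw .$$

Then $D_\pm T=TD_\pm-\kappa T$ and $Tm=N(p+q)z$. Applying $T$ once and twice to $D_+w=p$ and to (3) gives

$$(D_++\kappa)z=Tp,\qquad (D_-+2\kappa)Tp=Tg-pT\kappa=\frac{f'(w)+O(1/r)}{r^2}\,z, \tag{15}$$

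$$(D_++2\kappa)T^2w=T^2p-zT\kappa,\qquad (D_-+3\kappa)T^2p=T^2g-3\,T\kappa\,Tp-pT^2\kappa . \tag{16}$$

Here $g$ and $\kappa$ are regarded as functions of $(r,w,m)$. Their partial derivatives in $(w,m)$ satisfy

$$g_w=f'(w)r^{-2}+O(r^{-3}),\qquad g_{ww},\ \kappa_m=O(r^{-2}).$$

All their other first and second partial derivatives in $(w,m)$ are $O(r^{-3})$.

We work where $r$ is so large that $\frac23\le h\le1$. For $P=(u_P,r_P)$ define

$$\mathcal K(P)=\{r\ge r_P,\ \ u_P-3(r-r_P)\le u\le u_P\},$$

$$A(P)=\sup_{\mathcal K(P)}r|z|,\qquad B(P)=\sup_{\mathcal K(P)}r^2|T^2w| .$$

The cone $\mathcal K(P)$ is invariant under the outward flows of $D_+$ and $D_-$. If $Q\in\mathcal K(P)$, then $\mathcal K(Q)\subset\mathcal K(P)$. By (11), $A$ and $B$ are bounded and $A$ is continuous.

**Lemma 9.** There are constants $C$ and $K\ge1$ such that the following hold for all large $r_P$.

(a) $A(P)\le\frac12\sup_{\mathcal K(P)}r|f'(w)z|+CA(P)/r_P$.

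(b) If $|w|\le1.1$ on $\mathcal K(P)$, then $B(P)\le KA(P)^2$.

(c) For each $\epsilon>0$ there are $\delta,R>0$ such that $r_P\ge R$ and $A(P)\le2\delta$ imply $|w|\le1+\epsilon$ on $\mathcal K(P)$.

*Proof.* By (11), the functions $z,Tp,T^2w,T^2p$ tend to zero uniformly as $r\to\infty$. So we may integrate (15) and (16) from infinity, along rays inside $\mathcal K(P)$. The integrating factors are $1+O(1/r_P)$. Write $A=A(P)$ and $B=B(P)$.

(a) Let $Y=\sup_{\mathcal K(P)}r|f'(w)z|$, so that $Y\le CA$. The second equation of (15) gives $|Tp|\le(Y+CA/r_P)/(2r^2)$. The first then gives $|z|\le(Y+CA/r_P)/(2r)$.

(b) On the cone, $|Tp|+|Tm|\le CAr^{-2}$ and $|T\kappa|\le CAr^{-4}$. Using $Tq=Tp-2T^2w$ and $A\le C$, we also get

$$|T^2m|\le C(B+A^2)r^{-3},\qquad |T^2\kappa|\le C(B+A^2)r^{-5}.$$

Since $|f'(w)|\le3$, the right side of the second equation of (16) is at most $(3B+CB/r_P+CA^2)r^{-4}$. Two integrations give

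$$B\le\big(\tfrac12+C/r_P\big)B+CA^2 .$$

This proves (b) for large $r_P$.

(c) If not, there are points $P_j$ with $r_{P_j}\to\infty$, $A(P_j)\to0$ and $|w(P_j)|>1+\epsilon$. Take the blow-down with $\lambda_j=r_{P_j}$ and $t_j=t(P_j)$. It has $|v(0,1)|\ge1+\epsilon$, and $v_t=0$ on the outgoing half-line from $(0,1)$. This contradicts Lemmas 6 and 7. $\square$

### 5.3. The gap

Since $f'(\pm1)=2$, estimate (a) just fails to be a contraction. This reflects the nonradiating linear solution $t/r$, which is the solution $tr^{-3}$ of [KLS]. The next lemma removes the obstruction by showing that $r|z|$ can be comparable to its supremum only where $|w|$ stays a definite distance below $1$.

**Lemma 10.** There are $\delta,R>0$ such that $r_P\ge R$ and $A(P)\le\delta$ imply $A(P)=0$.

*Proof.* Let $\epsilon=1/(256K)$ and take $\delta,R$ from Lemma 9(c). We may enlarge $R$. Suppose that $0<A:=A(P)\le\delta$.

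Fix $Q=(u,r)\in\mathcal K(P)$. Let $Q_s=(u+s,r)$ for $|s|\le s_0:=r/(16KA)$.

As long as $A(Q_s)\le2A$, parts (c) and (b) of Lemma 9 give $|w|\le1+\epsilon$ on $\mathcal K(Q_s)$ and $B(Q_s)\le4KA^2$. Recall that $\partial_uz=hT^2w$. So when a point of $\mathcal K(Q)$ is translated by $s$, the value of $rz$ changes by at most

$$4KA^2s_0/r=A/4 .$$

Since $A(Q)\le A$, continuity shows that these bounds hold for all $|s|\le s_0$.

Suppose that $r|z(Q)|\ge A/2$. Then $w_u=hz$ has constant sign on the segment $\{Q_s\}$, and $|w_u|\ge A/(8r)$ there. At one end of the segment we therefore have

$$|w|\ge|w(Q)|+\frac{As_0}{8r}=|w(Q)|+2\epsilon .$$

It follows that $|w(Q)|\le1-\epsilon$, and so $|f'(w(Q))|\le2-3\epsilon$.

If instead $r|z(Q)|<A/2$, then $r|f'(w)z|\le\frac32A$ at $Q$.

In both cases $r|f'(w)z|\le(2-3\epsilon)A$ at $Q$. Lemma 9(a) now gives

$$A\le\big(1-\tfrac32\epsilon+C/R\big)A,$$

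which is false for large $R$. $\square$

*Proof of Theorem 5.* For $P=(-\lambda,\lambda)$, the cone $\mathcal K(P)$ lies in $\{|t|\le2r\}$. By Lemma 8, $A(P)\to0$ as $\lambda\to\infty$.

On the connected set $\{r\ge R\}$, the continuous function $A$ takes no value in $(0,\delta]$. Hence $A\equiv0$ there. So $z=Tp=0$ for $r\ge R$.

On $a\le r\le R$, (15) is a homogeneous linear system for $(z,Tp)$ with bounded coefficients. Thus $Z(r)=\sup_u(|z|+|Tp|)$ satisfies $Z(r)\le C\int_r^RZ$, and $Z\equiv0$. By (4), $w_u=m_u=0$. Then $h$ and $\sigma$ are static too. $\square$

## 6. Static solutions

**Proposition 11.** Every element of $\mathfrak S_M$ is of one of the types 1–4 in Section 1. For each $M\ge0$, the set $\mathfrak S_M$ is countable.

The classification is essentially known, and we use the variables and local analysis of Breitenlohner, Forgács and Maison [BFM]. We include a proof because countability requires uniform versions of the estimates. We use the stable manifold theorem for analytic vector fields, including analytic dependence on parameters.

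If $M=0$, then $m\equiv0$ and $w\equiv\pm1$. Assume from now on that $M>0$. With $\theta=(1-w^2)/r$, the static equations are

$$m'=Nw'^2+\tfrac12\theta^2,\qquad (hw')'=\frac{\sigma f}{r^2},\qquad \sigma'=\frac{2\sigma w'^2}{r}. \tag{17}$$

The second equation can be written as $Nr^2w''+\Phi w'=f$.

### 6.1. Infinity

Let $s=\log r$. Then $w_{ss}-w_s-f(w)=O(e^{-s})$, and so

$$\big(\tfrac12w_s^2-W\big)_s=w_s^2+O(e^{-s}).$$

Thus $w_s\in L^2$ near infinity. It follows that $w_s\to0$ and that $w$ tends to $0$, $1$ or $-1$.

Put $\mu=r(M-m)$, so that $\mu_s=\mu-Nw_s^2-2W$. The variables $(1/r,w,w_s,\mu)$ solve an analytic autonomous system. Our solution tends to an equilibrium of this system.

At $w=0$ the eigenvalues are $-1$, $1$ and $(1\pm i\sqrt3)/2$. The stable manifold is a curve, namely the solution $w\equiv0$, $m=M-1/(2r)$. This solution belongs to $\mathfrak S_M$ exactly when $M\ge1$.

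At $w=1$ the linearization is diagonalizable, with eigenvalues $-1,-1,1,2$. By Poincaré's theorem, the flow on the stable manifold is analytically linearizable. So the solutions with $w\to1$ form a family $S_c$, analytic in $c\in\mathbb R$, with

$$w=1-c/r+O(r^{-2}).$$

Extend each $S_c$ inward as long as it is regular with $N>0$. Let $\mathcal C=\{c:S_c\in\mathfrak S_M\}$. This set is closed, because having $m<0$ somewhere is an open condition. By the symmetry $w\mapsto-w$, it remains to study $S_c$ for $c\in\mathcal C$.

Suppose $r_S=\rho>0$. Since $m$ is monotone, $N$ has a limit at $\rho$. If this limit were positive, then $w'$ would be in $L^2$, $w$ and $w'$ would be bounded, and the solution would extend. So the limit is zero, and $N\le(r-\rho)/r$. The function $Nw'^2\ge(hw')^2/N$ is integrable, so

$$\liminf_{r\downarrow\rho}|hw'|=0. \tag{18}$$

If $r_S=0$, then $m\ge0$ gives

$$\int_0^1\theta^2dr<\infty. \tag{19}$$

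Next, $|w|\le1$. Indeed, if $w>1$ somewhere, there is $r_1$ with $w(r_1)>1$ and $w'(r_1)<0$. By (17), $w\ge w(r_1)$ and $hw'\le(hw')(r_1)<0$ on $(r_S,r_1]$. This contradicts (18) or (19). The case $w<-1$ is the same. In particular, $\mathcal C\subset[0,\infty)$.

Write $\mathcal C=\mathcal B\cup\mathcal R$, where $r_S>0$ on $\mathcal B$ and $r_S=0$ on $\mathcal R$.

### 6.2. Horizons

Let $n=\sqrt N\in(0,1]$. Define $\tau$ by $\dot r=rn$, where the dot is $d/d\tau$. Put

$$b=\dot w/r,\qquad y=r\sigma n,\qquad k=\dot y/y,\qquad H=\tfrac12\dot w^2-W .$$

Direct computation from (17) gives

$$\dot n=\tfrac12(1-n^2-\theta^2)-b^2,\qquad \dot k=1+2b^2-k^2,\qquad 2kn=1+n^2+\frac{4H}{r^2}, \tag{20}$$

$$\ddot w+(k-2n)\dot w=f,\qquad \dot H=-(k-2n)\dot w^2,\qquad \frac{d}{d\tau}\frac{yb}{r}=\frac{yf}{r^2}. \tag{21}$$

Note that $yb/r=hw'$ and $\ddot y=(1+2b^2)y$.

Let $c\in\mathcal B$ and $\rho=r_S$. The function $y$ is positive and convex in $\tau$, and it tends to zero as $r\downarrow\rho$. Hence it is increasing.

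*The variable $\tau$ has a finite limit as $r\downarrow\rho$.* Suppose instead that $\tau\to-\infty$. Then $\dot y^2-y^2$ is nondecreasing with limit zero at $-\infty$, so $k\ge1$. Near $-\infty$ we thus have $\dot H\le-\frac12\dot w^2$.

In that range $H\le0$. Otherwise $|\dot w|$ would be bounded below at all earlier times, contradicting $|w|\le1$. So $b$ is bounded and $\dot w\in L^2$ near $-\infty$. Also $k$ is bounded there, since otherwise its Riccati equation would blow up in finite backward time.

Now (20) gives $H\to-\rho^2/4<0$. By (21), $\dot w\to0$ and $w$ tends to a zero of $f$. This zero must be $0$, because $H$ has a negative limit. Hence $H\to-\frac14$, which is its smallest possible value. Since $H$ is nonincreasing, $w\equiv0$. This contradicts $w(\infty)=1$.

*The horizon is regular and nondegenerate.* Normalize $\tau=0$ at $\rho$. By (18) and (21), $yb/r\to0$. Since $y$ is increasing, (21) then gives $b=O(\tau)$.

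So $w$ has a limit $w_h$, and $\theta$ has a limit $\theta_h$. The linear equation for $y$ gives $y\sim y_1\tau$ with $y_1>0$, and $k\tau\to1$. By (20), $n/\tau\to(1-\theta_h^2)/2$. This limit is positive, because $\sigma=y/(rn)\le1$.

Therefore $\sigma(\rho)>0$ and $N'(\rho)=(1-\theta_h^2)/\rho>0$. By l'Hôpital's rule, $w'=hw'/h$ tends to the value of $f/\Phi$ at the horizon.

*The local family.* Use the derivative $N\,d/dr$ and the unknowns $(r,w,N,w')$. The equations become an analytic autonomous system. It has a surface of equilibria $\{N=0,\ w'=f/\Phi,\ \theta^2<1\}$, with normal eigenvalues $\pm\Phi/r^2$.

The solutions just found lie on the unstable curves of these equilibria. So they are determined by $(\rho,w_h)$ and are analytic in $(r,\rho,w_h)$; see also [BFM]. Since $N'(\rho)>0$, the map $(r,\rho,w_h)\mapsto(r,w,N)$ is a local diffeomorphism at $r=\rho$. Near a given horizon, the family is therefore described by one analytic equation

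$$w'=\mathcal P(r,w,N). \tag{22}$$

**Claim A.** Near any $c_0\in\mathcal B$, the sets $\mathcal C$ and $\mathcal B$ coincide and form the zero set of an analytic function.

*Proof.* Let $c\in\mathcal C$. Since $0<n\le1$, (20) gives $\int_Ib^2d\tau\le\frac32$ on every interval with $|I|\le1$.

Suppose $k=k_1>5$ at $r_1=r(\tau_1)$. For $s\le1$, as long as the solution exists,

$$k(\tau_1-s)\ge k_1-4+\int_0^sk(\tau_1-s')^2ds' .$$

So the $\tau$-length of $(r_S,r_1)$ is at most $1/(k_1-4)$. In particular $r_S>0$. Moreover, $\log(r_1/r_S)=O(1/k_1)$ and $|w_h-w(r_1)|=O(r_1k_1^{-1/2})$.

For $S_{c_0}$ we have $k\to\infty$ at the horizon. Choose $r_1$ close to this horizon, and then take $c\in\mathcal C$ close to $c_0$. The estimates above show that $c\in\mathcal B$, with horizon data as close as we wish to those of $c_0$. So (22) holds at $r_1$.

Conversely, if $c$ is near $c_0$ and (22) holds at $r_1$, then $c\in\mathcal B$. This is an analytic condition on $c$. $\square$

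**Claim B.** On any open interval contained in $\mathcal B$, the horizon radius is constant.

*Proof.* This is the first law of black hole mechanics [SuW]. Differentiating (17) in $c$ gives

$$\big(\sigma\,\partial_cm-2hw'\,\partial_cw\big)'=0 .$$

The bracket vanishes at infinity, because $M$ is fixed. So $\partial_cm=0$ at the horizon. Differentiating $N(\rho(c),c)=0$ gives $N'(\rho)\,d\rho/dc=0$. $\square$

### 6.3. Centers

Let $c\in\mathcal R$. Where $r\le\frac12$ and $|w|\le\frac12$, we have $\theta\ge\frac32$, and (20) gives

$$\dot n\le-\tfrac14\theta^2-b^2\le-\theta|b|\le-3|\dot w| .$$

Since $0<n\le1$, the function $|w|$ cannot travel between $0$ and $\frac12$ within $r\le\frac12$. Together with (19), this shows that $w$ has no zero there.

By symmetry, assume $0<w<1$ on $(0,\frac12]$. Then $hw'$ is strictly decreasing. If $w'\ge0$ at some point, then $w$ stays away from $1$ as $r\to0$, contradicting (19). So $w'<0$, and (19) gives $w(0+)=1$.

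Fix $r_1\le\frac12$ with $w(1+w)>\frac74$ at $r_1$. Let $X=1-w$ and $\xi=rX'/X>0$. Since $\Phi\le r(1-N)$, on $(0,r_1]$ we have

$$N(r\xi'+\xi^2-\xi)+(1-N)\xi\ge w(1+w)>\tfrac74 .$$

Wherever $\xi\le\frac32$, this gives $r\xi'\ge\frac14$. Then $\xi$ would become negative at a smaller radius. Hence $\xi>\frac32$, and $X\le(r/r_1)^{3/2}$.

The positive increasing function $hX'$ tends to zero at $r=0$, since otherwise $X'$ would be bounded below. Integrate (17), using that $\sigma$ is increasing and that $m(0+)=0$. This gives $NX'\le Cr^{1/2}$, and then $m\le Cr^2$. So for small $r$,

$$(\alpha,\beta,\omega):=(X/r,\ X',\ 2m/r)=O(r^{1/2}), \tag{23}$$

with constants depending only on $r_1$.

In the variable $s=\log r$ we have $r_s=r$ and

$$\alpha_s=\beta-\alpha,\quad (1-\omega)\beta_s=w(1+w)\alpha-(\omega-\theta^2)\beta,\quad \omega_s=-\omega+2(1-\omega)\beta^2+\theta^2 ,$$

where $w=1-r\alpha$ and $\theta=(1+w)\alpha$. The origin is a hyperbolic equilibrium with eigenvalues $1,1,-1,-2$.

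By (23), our solution lies on its analytic unstable manifold. This manifold consists of the usual regular-center solutions, which are analytic in $r$ with $w=1+O(r^2)$ and $m=O(r^3)$. The classification is now complete.

The same $r_1$ works for all $c\in\mathcal R$ near a given $c_0\in\mathcal R$. So (23) is uniform in such $c$. Hence, for $c$ near $c_0$, we have $c\in\mathcal R$ exactly when the data of $S_c$ at a fixed small radius lie on the local unstable manifold. This proves:

**Claim C.** Near any $c_0\in\mathcal R$, the set $\mathcal R$ is the common zero set of finitely many analytic functions.

### 6.4. Countability

Suppose $\mathcal B$ has a non-isolated point. By Claim A, it has nonempty interior. Let $c_0\ge0$ be the left endpoint of a component of the interior. Then $c_0\in\mathcal C$.

If $c_0\in\mathcal B$, Claim A makes $c_0$ an interior point, which is absurd. If $c_0\in\mathcal R$, continuous dependence gives $r_{S_c}\to0$ as $c\downarrow c_0$. This contradicts Claim B. So $\mathcal B$ is discrete.

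Suppose $\mathcal R$ has a non-isolated point. By Claim C, it has nonempty interior. The left endpoint of a component of the interior lies in $\mathcal C$. It is not in $\mathcal B$, by Claim A. It is not in $\mathcal R$, by Claim C. This contradiction shows that $\mathcal R$ is discrete.

Hence $\mathcal C$ is countable, and Proposition 11 follows. $\square$

## 7. Proof of Theorem 1

Let $u_j\to\infty$. By Proposition 4 and Theorem 5, a subsequence of the translates converges on $\mathbb R\times[R_0,\infty)$ to a static solution $S$ of mass $M_f$. Extend $S$ to its maximal interval $(r_S,\infty)$. Let $a_*$ be the infimum of the radii admissible for this subsequence.

Let $a$ be admissible. By Theorem 5, every subsequential limit on $\{r\ge a\}$ is static. By ODE uniqueness, it equals $S$. Hence $a_*\ge r_S$, and the whole subsequence converges to $S$ on $\{r>a_*\}$.

Suppose $a_*>r_S$. Since $2m_S(a_*)<a_*$, there is $\eta>0$ with

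$$2m_S(a_*+\eta)<a_*-2\eta .$$

The mass $m$ is nondecreasing in $r$. So for each $\ell$ and all large $j$, we have $2m<a_*-2\eta$ on $\{|u-u_j|\le\ell,\ r\le a_*+\eta\}$. This makes $a_*-\eta$ admissible, a contradiction.

Therefore $a_*=r_S$. It follows that $m_S\ge0$, so $S\in\mathfrak S_{M_f}$. Proposition 4 also gives $r_S\ge\lim r_0$.

The curve $u\mapsto(w,p,m)(u,R_0)$ is bounded and continuous, so its set of limit points is connected. Each limit point is the data at $R_0$ of an element of $\mathfrak S_{M_f}$. By Proposition 11, the set of limit points is countable. It is therefore a single point.

So $S$ does not depend on the sequence. As $u\to\infty$,

$$(w,\ p,\ m,\ \sigma,\ w_u+\tfrac12\nu)\longrightarrow(w_S,\ w_S',\ m_S,\ \sigma_S,\ 0)$$

locally uniformly on $(r_S,\infty)$.

It remains to control the region $r\ge R$ for large $R$. There, by Section 2,

$$1-\sigma\le C/R,\qquad |w_u+\tfrac12\nu|\le CR^{-1/4},\qquad 0\le M(u)-m\le E(u,R),$$

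$$\int_R^\infty\Big(p^2+\frac{w^4}{r^2}\Big)dr\le C\big(E(u,R)+1/R\big).$$

The same bounds hold for $S$. By Proposition 3, letting $u\to\infty$ and then $R\to\infty$ completes the proof. $\square$

## 8. Proof of Theorem 2

We follow Dafermos's argument [D] that a trapped sphere forces null infinity to be complete. We use the standard local existence and continuation theory for the characteristic problem in $\{r>0\}$. There the equations form a semilinear wave system in $1+1$ dimensions.

The Raychaudhuri equations say that $r_U/\Omega^2$ is nonincreasing in $U$ and that $r_V/\Omega^2$ is nonincreasing in $V$. In particular, $r_U<0$ everywhere.

On a past set where $r_V>0$, we have

$$N=-4r_Ur_V/\Omega^2>0,\qquad 0\le m\le M_0,\qquad r\ge r(U_1,0)>0 .$$

Put $\lambda=r_V/N$ and $\gamma=-2r_U/N$. The equations give

$$\partial_U\log\lambda=\frac{2w_U^2}{rr_U},\qquad \partial_V\log\gamma=\frac{2w_V^2}{rr_V},\qquad \partial_V\log|r_U|=\frac{\lambda\Phi}{r^2},$$

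$$m_V\ge\frac{w_V^2}\lambda,\qquad w_{UV}=\frac{r_U\lambda f}{r^2},\qquad \Omega^2=-4r_U\lambda .$$

*Continuation.* Consider such a past set on which $V$ is bounded. There $\lambda$ is bounded above, so $\int w_V^2dV$ and $w$ are bounded. The equations then bound, in turn, $\log|r_U|$, the derivatives $w_U$ and $w_V$, $\log\lambda$, $\log\Omega$ and $r_V$. Hence the solution extends smoothly to the closure of the set.

Call $U'$ *good* if the solution exists on $[0,U']\times[0,\infty)$ with $r_V>0$, and $r\to\infty$ as $V\to\infty$. Then $0$ is good and $U_1$ is not.

*Openness.* Let $U'$ be good. Choose $V_1$ with $r(U',V_1)>4M_0$. For small $\epsilon$, the solution exists on $[0,U'+\epsilon]\times[0,V_1]$, with $r_V>0$ and $r(\cdot,V_1)>4M_0$.

For $V\ge V_1$ we have $N\ge\frac12$ as long as $r_V>0$. Since $r_V=N\lambda$, the continuation argument gives existence and $r_V>0$ for all $V$. Moreover,

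$$\int_V^\infty\partial_V\log\gamma\,dV'\le\frac{4M_0}{r(U,V)}\qquad(V\ge V_1).$$

So $\gamma$ and $r_U$ are bounded for $V\ge V_1$, and $r\to\infty$ uniformly in $U$. Thus $U'+\epsilon$ is good.

The good values therefore form an interval $[0,U_*)$, and $\{U<U_*\}$ is the exterior region. On it, $\gamma$ increases to a positive continuous limit $\gamma_\infty(U)$. Define

$$du=\gamma_\infty\,dU,\qquad \sigma=\gamma/\gamma_\infty .$$

Then $(u,r)$ are Bondi coordinates with the regularity required in Section 1. Along each ingoing ray, $dr/du=-h/2\ge-\frac12$.

*Completeness.* Suppose $u\to u_*<\infty$ as $U\uparrow U_*$. The solution extends to $U=U_*$, and

$$r(U_*,V)\ge r(0,V)-u_*/2\longrightarrow\infty\qquad\text{as }V\to\infty .$$

By the Raychaudhuri equation, $r_V>0$ on this whole cone. So $U_*$ is good, a contradiction.

Hence $u$ ranges over $[0,\infty)$, and the exterior region is a complete solution with inner boundary $V=0$. Theorem 1 applies and gives $r_S\ge r(U_1,0)>0$. So the limit is a black hole. $\square$
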